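\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{\bf On the resolution into Gaussian solitary waves \\ in the log-KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time behavior of finite-energy solutions of arbitrary size to the logarithmic Korteweg--de Vries (log--KdV) equation, a model for compression waves in Hertzian chains. Since Hertzian contacts support no tension, we first impose $v\geq0$ as a unilateral constraint. We construct global solutions for all nonnegative data in the energy space and prove soliton resolution: as $t\to\infty$, each solution approaches a finite or countable sum of Gaussian solitary waves, strongly in $L^2(\R)$, with no radiation left over.

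Without the constraint, we prove that the same conclusion holds if and only if the negative part of the solution tends to zero uniformly. For resolution in a region $x>ct$, a fixed small bound on the negative part is enough. The proofs rest on a monotonicity formula which is valid at all amplitudes and whose dissipation vanishes only on Gaussians.
\end{abstract}

\section{Introduction}

An impact on an unloaded chain of beads in Hertzian contact is observed to break up into a train of solitary waves \cite{Nesterenko}. When the exponent $\alpha>1$ of the contact force is close to one, long waves in the chain are described by the log--KdV equation \cite{Chat,JP}
\begin{equation}\label{logKdV}
v_t+v_{xxx}+(v\log|v|)_x=0,\qquad x\in\R,\quad t>0 .
\end{equation}
For each speed $c\in\R$, it has the solitary wave $G_c(x-ct)$, where
\begin{equation}\label{Gaussian}
G_c(x):=e^{c+\frac12-\frac{x^2}{4}},\qquad m(c):=\|G_c\|_{L^2}^2=\sqrt{2\pi}\,e^{2c+1}.
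\end{equation}
The energy and the energy space are
\begin{gather*}
E(v):=\int_\R\cE\,dx,\qquad \cE:=\tfrac12v_x^2-\tfrac12v^2\log|v|+\tfrac14v^2,\\
X:=\{v\in H^1(\R):\ v^2\log|v|\in L^1(\R)\}.
\end{gather*}
A set is called bounded in $X$ if $\|v\|_{H^1}+\|v^2\log|v|\|_{L^1}$ is bounded on it. We write $v_\pm:=\max(\pm v,0)$.

Carles and Pelinovsky \cite{CP} constructed global weak solutions in $X$ and obtained orbital stability of $G_0$, conditionally on uniqueness and continuous dependence. They also showed that the linearized operator has discrete spectrum, which they took as evidence against asymptotic stability. Pelinovsky \cite{P17} later found that the linearized flow is dissipative in a space with a Gaussian weight. These stability results concern a neighborhood of one wave. The purpose of this work is to address the question behind them: does an \emph{arbitrary} pulse break up into Gaussian solitary waves?

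This is the soliton resolution problem. For the KdV equation it is treated by inverse scattering \cite{ES}. For non-integrable equations of KdV type, the published theory describes solutions close to one solitary wave or to a sum of separated ones \cite{MM01,MM08,MMT,Fr}; see also \cite{crit} for the critical equation near the ground state mass. Large-data resolution theorems without integrability are known for radial energy-critical wave equations \cite{DKM,JL}.

The sign of $v$ matters here. The Hertzian force is $v_+^\alpha$, and the logarithm arises from the quotient $(v_+^\alpha-v)/(\alpha-1)$ as $\alpha\to1$. For $v>0$ this quotient tends to $v\log v$. For $v<0$ it equals $|v|/(\alpha-1)$, which is a penalty on negative values. This leads us to consider, along with \eqref{logKdV}, the \emph{constrained log--KdV equation}
\begin{equation}\label{constrained}
v_t+v_{xxx}+(v\log v+\lambda)_x=0,\qquad v\geq0,\quad\lambda\geq0,\quad\lambda v=0,
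\end{equation}
with a multiplier $\lambda\in L^2_{\rm loc}$. It coincides with \eqref{logKdV} wherever $v>0$, and it is solved by the Gaussians. We use the chain only as motivation and do not derive \eqref{constrained} from it rigorously.

We do not rely on uniqueness. Instead, as for the Navier--Stokes equations \cite{CKN}, we work with all weak solutions that obey a local energy inequality.

\begin{defi}\label{def-suitable}
A continuous distributional solution $v$ of \eqref{logKdV} or \eqref{constrained} on $\R\times[0,\infty)$ is \emph{suitable} if $\{v(t)\}_{t\geq0}$ is bounded in $X$, the functions $v_{xx}^2$ and $v_x^2\log|v|$ are locally integrable, and the following two properties hold.

(i) In the sense of distributions,
\begin{equation}\label{mass-law}
\partial_t(v^2)+\partial_x\left[(v^2)_{xx}-3v_x^2+v^2\log|v|+\tfrac12v^2\right]=0 .
\end{equation}

(ii) There is a set $\cT\subset(0,\infty)$ of full measure such that, for $t_1<t_2$ in $\cT$,
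\begin{multline}\label{energy-law}
\Big[\int a\,\cE\,dx\Big]_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\Big\{(a_t+a_{xxx})\,\cE\\
-a_x\left(\tfrac32v_{xx}^2-2(1+\log|v|)v_x^2+\tfrac12v^2\log^2|v|\right)\Big\}dx\,dt
\end{multline}
for every smooth $a$ on $\R\times[t_1,t_2]$ with $a_x\geq0$ which vanishes near $x=-\infty$ and is equal to a constant near $x=+\infty$.
\end{defi}

We set $v_x^2\log|v|=0$ on $\{v=0\}$, where $v_x=v_{xx}=0$ almost everywhere. For smooth, positive, rapidly decaying solutions, \eqref{mass-law} and \eqref{energy-law} are the usual conservation laws. The first theorem provides suitable solutions for all data.

\begin{theo}\label{theorem-existence}
For every $v_0\in X$, equation \eqref{logKdV} has a suitable solution with $v(0)=v_0$. If $v_0\geq0$, so does equation \eqref{constrained}. These solutions satisfy $\|v(t)\|_{L^2}=\|v_0\|_{L^2}$ and $E(v(t))\leq E(v_0)$ for all $t\geq0$.
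\end{theo}

Our main result describes every suitable solution of the constrained equation, on the whole line and for all large times.

\begin{theo}\label{theorem-resolution}
Let $v$ be a nonzero suitable solution of \eqref{constrained}. There exist a finite or infinite sequence of speeds $c_1\geq c_2\geq\dots$ and positions $x_j(t)$ such that, as $t\to\infty$,
\begin{equation}\label{positions}
\frac{x_j(t)}{t}\to c_j,\qquad x_j(t)-x_{j+1}(t)\to\infty,
\end{equation}
and
\begin{equation}\label{resolution}
\Big\|v(t)-\sum_jG_{c_j}(\cdot-x_j(t))\Big\|_{L^2(\R)\cap L^\infty(\R)}\to0 .
\end{equation}
In particular, $\sum_jm(c_j)=\|v(0)\|_{L^2}^2$.
\end{theo}

For the unconstrained equation, the negative part is the only obstruction to \eqref{resolution}.

\begin{theo}\label{theorem-criterion}
{\rm(a)} For every $A\geq4$ there exists $\theta>0$ with the following property. Let $v$ be a suitable solution of \eqref{logKdV} or \eqref{constrained} with $|v|\leq A$, let $c_0\geq-A$, and assume that
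\begin{equation}\label{lower-bound}
v(x,t)\geq-\theta\quad\text{for all } x\geq c_0t \text{ and all large } t .
\end{equation}
Then there are finitely many speeds $c_1\geq\dots\geq c_N>c_0$, with $N\geq0$, and positions satisfying \eqref{positions}, such that for every $c>c_0$ different from the $c_j$,
\begin{equation}\label{resolution-cone}
\Big\|v(t)-\sum_{c_j>c}G_{c_j}(\cdot-x_j(t))\Big\|_{L^2(x>ct)}\to0\quad\text{as } t\to\infty .
\end{equation}

{\rm(b)} A nonzero suitable solution of \eqref{logKdV} satisfies the conclusion of Theorem~\ref{theorem-resolution} if and only if $\|v_-(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{theo}

\begin{rem}
No smallness, no spatial weight and no closeness to solitary waves is assumed. The Gaussians may undergo any number of collisions before they separate, and equal limiting speeds are allowed. There is no dispersive term in \eqref{resolution}, because spreading a fixed amount of mass costs unbounded energy.
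\end{rem}

\begin{rem}
Condition \eqref{lower-bound} does not require $v$ to be positive. For instance, for fixed $A$ it holds for the solutions of Theorem~\ref{theorem-existence} whose data are close enough to $G_0$ in $H^1$ and in energy. Indeed, the variational characterization of the Gaussian \cite{CL,Ar} keeps such solutions near its translates. We make no claim about solutions of \eqref{logKdV} with a persistently large negative part.
\end{rem}

The proofs come from one identity. For $c\in\R$, put
\begin{equation}\label{h-and-P}
h_c:=\tfrac12v_x^2-\tfrac12v^2(\log|v|-c),\qquad P_c:=v_{xx}+v(\log|v|-c).
\end{equation}
For $v>0$, let also $J_c:=v_x^2/v+v(\log v-c-\frac12)$. Both $P_c$ and $J_c$ vanish on $G_c$. Smooth positive solutions of \eqref{logKdV} satisfy
\begin{equation}\label{key}
(\partial_t+c\,\partial_x)h_c=\partial_x\left[\tfrac32\left(P_c-\tfrac12J_c\right)^2+\tfrac18J_c^2\right]-\tfrac12\partial_x^2\left(v\,\partial_xJ_c\right).
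\end{equation}
Thus, up to a derivative, the density $h_c$ crosses every line of speed $c$ from right to left, whatever the amplitude.

Several of the ideas that we use are borrowed. Weighted mass and energy identities go back to Kato \cite{Kato}. Their use as monotonicity formulas, in regions where the solution is small, is due to Martel and Merle \cite{MM01,MMT}. The closest precedent for \eqref{key} is Tao's comparison of the mass and energy fluxes for defocusing equations \cite{Tao}, which have no solitary waves. Completing squares modulo derivatives is common in entropy methods \cite{JM}. Our expanding weights are modelled on the propagation observables of Graf and Derezi\'nski in $N$-body scattering \cite{Graf,Der}.

Section~2 contains the proof of Theorem~\ref{theorem-existence}. Section~3 turns \eqref{key} into a monotonicity formula for suitable solutions with a small negative part. Section~4 proves Theorems~\ref{theorem-resolution} and \ref{theorem-criterion} and ends with a discussion.

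\section{Global suitable solutions}

As in \cite{CP}, we regularize the nonlinearity and pass to the limit. In addition, we keep track of the local conservation laws.

\subsection{Approximating solutions}

For \eqref{logKdV}, let $q\equiv0$. For \eqref{constrained}, let $q$ be a smooth function which vanishes on $[0,\infty)$, has $q'<0$ on $(-\infty,0)$, and is affine near $-\infty$. For $0<\eps\leq\frac12$, set
$$
f_\eps(v):=v\log\sqrt{v^2+\eps^2}+\eps^{-1}q(v),\qquad F_\eps(v):=\int_0^vf_\eps=W_\eps(v)-\eps^{-1}Q(v),
$$
where $Q(v):=\int_v^0q$. Then
\begin{equation}\label{W-bounds}
\tfrac12v^2\log|v|-\tfrac14v^2\leq W_\eps(v)\leq|v|^3,\qquad 0\leq Q(v)\leq v_-\,q(v),
\end{equation}
and $f_\eps'(v)\leq1+\log\sqrt{v^2+\eps^2}$.

By cutting off and mollifying, choose $v_0^\eps\in C_c^\infty(\R)$ such that $v_0^\eps\to v_0$ in $H^1$ and $(v_0^\eps)^2\log|v_0^\eps|\to v_0^2\log|v_0|$ in $L^1$. If $v_0\geq0$, take $v_0^\eps\geq0$. Since $f_\eps$ is smooth and subcritical, the equation $v_t+v_{xxx}+f_\eps(v)_x=0$ has a global solution $v^\eps\in C([0,\infty),H^\infty)$ with this datum \cite{Kato}. Put $\cE_\eps:=\frac12v_x^2-F_\eps(v)$. Dropping the superscript, we have
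\begin{align}
\partial_t(v^2)+\partial_x\left[(v^2)_{xx}-3v_x^2+2vf_\eps-2F_\eps\right]&=0,\label{mass-eps}\\
\partial_t\cE_\eps+\partial_x\left[(\cE_\eps)_{xx}-\tfrac32v_{xx}^2+2f_\eps'v_x^2-\tfrac12f_\eps^2\right]&=0.\label{energy-eps}
\end{align}

\subsection{Uniform estimates}

Mass and energy are conserved, and $\int\cE_\eps\,dx\leq E(v_0^\eps)$ by \eqref{W-bounds}. The Gagliardo--Nirenberg inequality then bounds $v^\eps$ in $H^1$, uniformly in $t$ and $\eps$. Let $K$ be the resulting bound on $|v^\eps|$. The density
$$
n_\eps:=\cE_\eps+(K+1)v^2=\tfrac12v_x^2+v^2+\left(Kv^2-W_\eps\right)+\eps^{-1}Q
$$
is a sum of nonnegative terms, and it is uniformly bounded in $L^1(\R)$.

Since $f_\eps'(v^\eps)\leq C$, testing \eqref{energy-eps} against a fixed increasing weight shows that $v^\eps_{xx}$ and $f_\eps(v^\eps)$ are bounded in $L^2_{\rm loc}(\R\times[0,\infty))$. Hence so is $\lambda_\eps:=\eps^{-1}q(v^\eps)$.

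By \eqref{mass-eps} and \eqref{energy-eps}, the flux of $n_\eps$ is at most $(n_\eps)_{xx}+Cn_\eps$. Let $a(x):=(1+e^{-x})^{-1}$, so that $|a'''|\leq a'$. Then $\int a(x-(C+1)t-R)\,n_\eps\,dx$ is nonincreasing in $t$ for every $R$. By the choice of the data, it follows that for each $T$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \limsup_{\eps\to0}\ \sup_{t\leq T}\int_{x>R}n_\eps\,dx=0 .
\end{equation}

\subsection{Passage to the limit}

The equation bounds $v^\eps_t$ in $L^2_{\rm loc}H^{-2}_{\rm loc}$. Along a subsequence, $v^\eps\to v$ locally uniformly and, by interpolation, in $L^2_{\rm loc}H^1_{\rm loc}$. We may also assume that $v^\eps_{xx}\rightharpoonup v_{xx}$ and $\lambda_\eps\rightharpoonup\lambda\geq0$ in $L^2_{\rm loc}$. By Fatou's lemma, $\{v(t)\}$ is bounded in $X$.

In the constrained case, $\int Q(v^\eps)\,dx\leq C\eps$ gives $v\geq0$. Therefore $v^\eps\lambda_\eps=-v^\eps_-\lambda_\eps\to0$ in $L^2_{\rm loc}$, so $\lambda v=0$, and $\eps^{-1}Q(v^\eps)\to0$ in $L^2_{\rm loc}$ by \eqref{W-bounds}. In both cases, $v$ solves the required equation and \eqref{mass-eps} converges to \eqref{mass-law}.

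After a further extraction, there is a set $\cT$ of full measure on which $\cE_\eps(t)\to\cE(t)$ in $L^1_{\rm loc}(\R)$. By \eqref{tight}, $\int a\cE_\eps\,dx\to\int a\cE\,dx$ on $\cT$ for each weight $a$ allowed in \eqref{energy-law}. The terms $\iint(a_t+a_{xxx})\cE_\eps$ converge as well. The three remaining terms are lower semicontinuous. For $v_{xx}^2$ this is weak convergence. For $f_\eps^2$ it follows from weak convergence and
$$
(v\log|v|+\lambda)^2=v^2\log^2|v|+\lambda^2 .
$$
For $-f_\eps'v_x^2$ it follows from Fatou's lemma, because $-f'_\eps\geq-1-\log\sqrt{v^2+\eps^2}\geq-C$. This proves \eqref{energy-law} and the local integrability of $v_x^2\log|v|$.

For any suitable solution, cutting off in \eqref{mass-law} gives
\begin{equation}\label{mass-weighted}
\frac{d}{dt}\int b\,v^2dx=\int\left\{(b_t+b_{xxx})v^2+b_x\left(-3v_x^2+v^2\log|v|+\tfrac12v^2\right)\right\}dx
\end{equation}
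for every smooth $b$ which is bounded together with its derivatives. The choice $b=1$ gives conservation of the $L^2$ norm. Lower semicontinuity of $\int n_\eps\,dx$ then gives $E(v(t))\leq E(v_0)$. Theorem~\ref{theorem-existence} follows.

\section{Monotonicity formula}

The flux in \eqref{key} is singular at the zeros of $v$. We first replace it by a regular one which retains the sum of squares. This is also what allows a small negative part.

\subsection{A sum of squares}

In this subsection $v,p,u$ are real variables, which stand for $v,v_x,v_{xx}$. For $v\neq0$, put
\begin{gather}
\omega:=\tfrac12+c-\log|v|,\qquad P:=u+\left(\tfrac12-\omega\right)v,\nonumber\\
\Lambda:=\tfrac32u^2+\left(2\omega-\tfrac{15}4\right)p^2+\left(\tfrac12\omega^2-\tfrac34\omega+\tfrac38\right)v^2 .\label{Lambda}
\end{gather}
Let $\Lambda^+:=\Lambda$ for $v<0$. For $v>0$, let
\begin{align}
\Lambda^+&:=\Lambda+\tfrac32(2-\omega)p^2+\tfrac32(1-\omega)vu\nonumber\\
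&\phantom{:}=\tfrac32\left(u-\tfrac12(\omega-1)v\right)^2+\left(\tfrac12\omega-\tfrac34\right)p^2+\tfrac18\omega^2v^2 .\label{Lambda-plus}
\end{align}

\begin{lem}\label{lemma-squares}
For every $A\geq4$ there exist $\theta\in(0,e^{-A})$, a constant $C$, and a locally Lipschitz function $\Theta(v,p)$ on $[-\theta,A]\times\R$, of class $C^1$ for $v\neq0$, with the following property. For $|c|\leq A$, $v\in[-\theta,A]\setminus\{0\}$ and $p,u\in\R$, the quantity
$$
Y:=\Lambda^+-p\,\Theta_v-u\,\Theta_p
$$
satisfies
\begin{equation}\label{coercive}
P^2\leq CY,\qquad\left|\Theta-\tfrac12\omega v_+p\right|^2\leq Cp^2\,Y .
\end{equation}
\end{lem}

\begin{proof}
We take $\Theta$ odd in $p$. Then $Y$ is even in $p$, and we may assume $p\geq0$. Define
$$
r:=\sqrt{p^2+v_-^2},\qquad\Omega^2:=\frac65\log\Big(\frac1r+\frac1\theta\Big),\qquad\Omega_0^2:=\frac65\log\frac1\theta,\qquad p_1:=2A\Omega_0 .
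$$
We choose $\theta$ small, that is, $\Omega_0$ large in terms of $A$. We have $\Omega\geq\Omega_0$ and $|r\,\partial_r\Omega|\leq1/\Omega$. Moreover, $\Omega^2\leq\Omega_0^2+1$ for $r\geq\theta$, and
\begin{equation}\label{omega-large}
\omega\geq\tfrac56\Omega^2-A-1\quad\text{whenever } |v|\leq\min(r,\theta).
\end{equation}
Set $\Theta(v,0):=0$ and, for $p>0$,
$$
\Theta:=\begin{cases}
\dfrac{p^3-(p-\Omega v)_+^3}{2v}-\dfrac{v\,(p-p_1)_+^3}{6A^2},&v>0,\\[2mm]
\tfrac32\,\Omega p^2,&v\leq0 .
\end{cases}
$$
This function is continuous, it is $C^1$ for $v\neq0$, and its gradient is locally bounded. For $v>0$, completing the square in $u$ gives
\begin{gather}
Y=\tfrac32\left(u-\tfrac12(\omega-1)v-\tfrac13\Theta_p\right)^2+\cR,\label{square}\\
\cR:=-\tfrac16\Theta_p^2-\tfrac12(\omega-1)v\,\Theta_p-p\,\Theta_v+\left(\tfrac12\omega-\tfrac34\right)p^2+\tfrac18\omega^2v^2.\nonumber
\end{gather}

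\emph{Case 1: $v>0$ and $p\leq\Omega v$.} Here $p\leq p_1$, so $\Theta=p^3/(2v)$. With $J:=p^2/v-\omega v$, we find
$$
Y=\tfrac32\left(P-\tfrac12J\right)^2+\tfrac18J^2,\qquad\Theta-\tfrac12\omega vp=\tfrac12pJ .
$$
This gives \eqref{coercive}.

\emph{Case 2: $v>0$ and $p>\Omega v$.} Put $\tau:=\Omega v/p\in(0,1)$ and $s:=\omega/\Omega^2$. Since $\log(1/p)\leq\frac56\Omega^2$, we have
$$
-2A\leq\omega\leq\tfrac56\Omega^2+\log\Omega+A+1+\log(1/\tau).
$$
Hence $|\tau s|\leq1$, and $s\leq\frac9{10}$ if $\tau\geq\frac1{10}$.

Let $\Theta^0:=\frac32\Omega p^2-\frac32\Omega^2pv+\frac12\Omega^3v^2$ be the first term of $\Theta$, and let $\cR^0$ be the corresponding value of $\cR$. Then
$$
\Theta^0_v=\Omega^2p\left(\tau-\tfrac32\right),\qquad\Theta^0_p=\Omega p\left(3-\tfrac32\tau+O(\Omega^{-2})\right)\geq0 .
$$
Substitution gives $\cR^0=\Omega^2p^2\,\Gamma+O(p^2)$, with an absolute constant in the remainder and
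$$
\Gamma:=\tfrac12s(1-\tau)^2+\tfrac12(1-s)\tau(1-\tau)+\tfrac18(1-s)^2\tau^2 .
$$
If $s<0$, then $\Gamma\geq\frac18\tau-\frac12|s|$. If $s\geq0$ and $\tau\leq\frac1{10}$, then $\Gamma\geq\frac13(s+\tau)$. If $s\geq0$ and $\tau\geq\frac1{10}$, the three terms of $\Gamma$ are nonnegative and the last one exceeds $10^{-5}$.

The second term of $\Theta$ adds $\delta:=-v(p-p_1)_+^2/(2A^2)\leq0$ to $\Theta_p$. Therefore
\begin{align*}
\cR-\cR^0&=-\tfrac13\Theta^0_p\delta-\tfrac16\delta^2-\tfrac12(\omega-1)v\delta+\frac{p\,(p-p_1)_+^3}{6A^2}\\
&\geq\frac{(p-p_1)_+^4}{8A^2}-Ap^2 .
\end{align*}
Altogether, with $C_1$ depending only on $A$,
\begin{equation}\label{R-lower}
\cR\geq p^2\Big[10^{-6}\Big(\omega_++\frac{\Omega^3v}{p}\Big)-C_1\Big]+\frac{(p-p_1)_+^4}{8A^2}.
\end{equation}
We distinguish three ranges of $p$.
\begin{itemize}
\item If $p\leq\theta$, the bracket is at least $10^{-7}\Omega^2$ by \eqref{omega-large}.
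\item If $\theta\leq p\leq2p_1$, then
$$\omega_++\Omega^3v/p\geq(\log(1/v)-A)_++\Omega_0^2v/(4A).$$
The right side tends to infinity with $\Omega_0$, uniformly in $v$. So the bracket is at least $1$.
\item If $p\geq2p_1$, half of the last term in \eqref{R-lower} is at least $\Omega_0^2p^2/16\geq(C_1+1)p^2$.
\end{itemize}
Since $\Omega$ is bounded for $p\geq\theta$, in all three ranges we obtain
$$
Z^2\leq C\cR,\qquad Z:=\Omega p+(p-p_1)_+^2 .
$$
On the other hand, $(1+|\omega|)v+|\Theta_p|\leq CZ$ and $|\Theta|\leq CpZ$. By \eqref{square}, $u^2+Z^2\leq CY$, and \eqref{coercive} follows.

\emph{Case 3: $v<0$.} Here $\Theta_p=3\Omega p\,(1+O(\Omega^{-2}))$ and $p\,\Theta_v=O(p^2)$. Thus
$$
Y=\tfrac32\left(u-\tfrac13\Theta_p\right)^2+\left(2\omega-\tfrac32\Omega^2+O(1)\right)p^2+\left(\tfrac12\omega^2-\tfrac34\omega+\tfrac38\right)v^2 .
$$
By \eqref{omega-large}, the coefficient of $p^2$ is at least $\Omega^2/7$, and that of $v^2$ is at least $\omega^2/4\geq1$. Hence $u^2+\Omega^2p^2+\omega^2v^2\leq CY$, and \eqref{coercive} follows again.
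\end{proof}

\subsection{Expanding weights}

Fix $\chi\in C_c^\infty(\R)$ with support in an interval $I$. Let $z(t)$ and $R(t)$ be affine functions with slopes $\sigma$ and $\kappa$, where $|\kappa|\leq1$. Define
\begin{gather}
y:=\frac{x-z(t)}{R(t)},\qquad c(x,t):=\sigma+\kappa y,\qquad\phi:=\frac{\chi(y)^2}{R(t)},\nonumber\\
a:=\int_{-\infty}^y\chi(s)^2ds,\qquad b:=\int_{-\infty}^y(\sigma+\kappa s)\chi(s)^2ds,\nonumber\\
\cF(t):=\frac12\int\left[a\left(v_x^2-v^2\log|v|\right)+b\,v^2\right]dx .\label{F}
\end{gather}
The function $c(x,t)$ is the speed of the line $y={\rm const}$ through $(x,t)$. We use the notation \eqref{h-and-P} also for variable $c$.

\begin{prop}\label{prop-monotone}
Let $A$ and $\theta$ be as in Lemma~\ref{lemma-squares}, let $v$ be suitable, and let $t_1<t_2$ belong to $\cT$. Assume that $R\geq1$ on $[t_1,t_2]$, and that $|c|\leq A$ and $-\theta\leq v\leq A$ whenever $y\in I$ and $t\in[t_1,t_2]$. Then
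\begin{equation}\label{monotone}
\cF(t_2)+\frac1C\int_{t_1}^{t_2}\!\!\int\phi\,P_c^2\,dx\,dt\leq\cF(t_1)+C\int_{t_1}^{t_2}\frac{dt}{R(t)^3},
\end{equation}
where $C$ depends only on $\chi$, $A$ and the bound of $v$ in $X$.
\end{prop}

\begin{proof}
We have
$$
a_x=\phi,\qquad a_t=-c\phi,\qquad b_x=c\phi,\qquad b_t=-c^2\phi,
$$
and $\cF=\int a\cE\,dx+\int(\frac12b-\frac14a)v^2dx$. We add \eqref{energy-law} and \eqref{mass-weighted}. With $L:=\log|v|-c$, the terms without derivatives of $\phi$ combine into $-\phi$ times
$$
\tfrac32v_{xx}^2-\left(2L+\tfrac{11}4\right)v_x^2+\left(\tfrac12L^2+\tfrac14L+\tfrac18\right)v^2 .
$$
This is the expression $\Lambda$ in \eqref{Lambda}, evaluated at $(v,v_x,v_{xx})$. The other terms are $\phi_{xx}h_0+\frac12(c\phi)_{xx}v^2$. The functions $\phi_{xx}$, $(c\phi)_{xx}$, $(c\phi_x)_x$ and $\phi_x^2/\phi$ are all $O(R^{-3})$, and $v$ is bounded in $X$. Hence
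$$
\cF(t_2)-\cF(t_1)\leq\int_{t_1}^{t_2}\Big(-\int\phi\Lambda\,dx+CR^{-3}\Big)dt .
$$

Fix a time at which $v\in H^2_{\rm loc}$ and $v_x^2\log|v|\in L^1_{\rm loc}$. Then $v_+^2$ and $v_+^2\log|v|$ belong to $W^{2,1}_{\rm loc}$, and \eqref{Lambda-plus} reads
$$
\Lambda^+=\Lambda+\tfrac34\left[(v_+^2\log|v|)_{xx}-c\,(v_+^2)_{xx}\right].
$$
Integrating by parts twice gives $\int\phi\Lambda=\int\phi\Lambda^++O(R^{-3})$.

The function $x\mapsto\Theta(v,v_x)$ is absolutely continuous. Its derivative is $v_x\Theta_v+v_{xx}\Theta_p$ where $v\neq0$, and it vanishes almost everywhere on $\{v=0\}$. Setting $Y=0$ on that set, we obtain
$$
\int\phi\Lambda^+dx=\int\phi Y\,dx-\int\phi_x\left(\Theta-\tfrac12\omega v_+v_x\right)dx-\frac12\int\phi_x\,\omega v_+v_x\,dx .
$$
By \eqref{coercive}, the second integral is at most $\frac12\int\phi Y+C\int v_x^2\phi_x^2/\phi$ in absolute value. The third is $O(R^{-3})$, because
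$$
2\omega v_+v_x=\left(v_+^2(1-\log|v|)\right)_x+c\,(v_+^2)_x .
$$
Thus $\int\phi\Lambda\geq\frac12\int\phi Y-CR^{-3}$. Since $P_c^2\leq CY$, this proves \eqref{monotone}.
\end{proof}

We will also use the identity $h_c=\frac14(v^2)_{xx}-\frac12vP_c$. For $\zeta\in C_c^\infty(\R)$, it yields
\begin{equation}\label{static}
\Big|\int\zeta\,h_c\,dx\Big|\leq C\|\zeta\|_{L^\infty}\|P_c\|_{L^2({\rm supp}\,\zeta)}+C\|\zeta''\|_{L^\infty}.
\end{equation}

\section{Resolution into Gaussian solitary waves}

In Sections~4.1--4.3, $v$ satisfies the assumptions of Theorem~\ref{theorem-criterion}(a), with $\theta$ from Lemma~\ref{lemma-squares}. Constants may depend on $v$. We first show that the mass acquires a discrete distribution of velocities. We then show that the mass travelling at each velocity is, at all large times, a sum of separated Gaussians.

\subsection{Limit profiles}

\begin{lem}\label{lemma-profile}
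Let $c\geq-A$, and let $U\in X$ satisfy $U\geq-\theta$ and $U''+U(\log|U|-c)=0$. Then $U$ is zero or a translate of $G_c$.
\end{lem}

\begin{proof}
The function $U$ is $C^2$. The quantity $(U')^2+U^2(\log|U|-c-\frac12)$ is constant and integrable, so it vanishes. If $U\neq0$, then $|U|=e^{c+1/2}>\theta$ at a maximum point of $|U|$. Hence $U$ is positive there. The differential equation is locally Lipschitz for $U>0$, and $G_c$ never vanishes, so $U$ is a translate of $G_c$.
\end{proof}

\begin{lem}\label{lemma-extraction}
Let $u_n$ be bounded in $X$, and let $I_n$ be intervals. Suppose that for any $x_n\in I_n$, every locally uniform subsequential limit of $u_n(x_n+\cdot)$ is zero or a translate of some $G_c$ with $c\geq-A$. Then, along a subsequence, there are finitely many speeds $c_j$ and points $x_n^j$, at bounded distance from $I_n$, such that $|x_n^i-x_n^j|\to\infty$ for $i\neq j$, $u_n(x_n^j+\cdot)\to G_{c_j}$ locally uniformly, and
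$$
\Big\|u_n-\sum_jG_{c_j}(\cdot-x_n^j)\Big\|_{L^2(I_n)}\to0 .
$$
\end{lem}

\begin{proof}
Suppose that some Gaussians have been found and that the remainder does not tend to zero uniformly on $I_n$. Choose points at which it stays away from zero. Their distance to the previous centers tends to infinity, so they produce a new Gaussian. Each Gaussian has mass at least $m(-A)$, so the process stops.

Now let $\delta\in(0,1)$. For $R$ large and then $n$ large, we have $|u_n|\leq\delta$ at all points of $I_n$ at distance more than $R$ from the centers. Moreover,
$$
\int_{|u_n|\leq\delta}u_n^2\,dx\leq\frac{\|u_n^2\log|u_n|\|_{L^1}}{\log(1/\delta)} .
$$
This gives the convergence in $L^2(I_n)$.
\end{proof}

\subsection{Asymptotic velocities}

Use \eqref{mass-weighted} with $b=(1+e^{-(x-\sigma t-R)/2})^{-1}$ and $\sigma=1+\log A<A-1$. Since $|b_{xxx}|\leq\frac14b_x$, the integral $\int bv^2dx$ is nonincreasing. Letting $R\to\infty$, we get
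\begin{equation}\label{right-empty}
\int_{x>(A-1)t}v^2\,dx\to0\quad\text{as } t\to\infty .
\end{equation}
We may therefore assume that $c_0<A-1$. Write $\xi:=x/t$ and, for a compact interval $K\subset(c_0,A)$, set
$$
D_K(t):=\int_{\xi\in K}P_\xi^2\,dx .
$$

\begin{prop}\label{prop-velocity}
For each such $K$, we have $\int^\infty D_K(t)\,dt/t<\infty$. Moreover, there are finitely many speeds $c_j\in(c_0,A-1]$, possibly repeated, such that for all $g\in C_c((c_0,\infty))$,
\begin{equation}\label{nu}
\int g(x/t)\,v^2\,dx\to\int g\,d\nu\quad\text{as } t\to\infty,\qquad\nu:=\sum_jm(c_j)\,\delta_{c_j}.
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop-monotone} with $z=0$ and $R=t$, so that $c=y=\xi$, and with $\chi$ supported in $(c_0,A)$. The functional $\cF$ is bounded. Hence it converges as $t\to\infty$ in $\cT$, and $\int^\infty D_K\,dt/t<\infty$.

Let $g\in C_c^\infty((c_0,A))$. Choose $\chi\in C_c^\infty((c_0,A))$ equal to $1$ on an interval $K\supset{\rm supp}\,g$, and $B>\|g''\|_{L^\infty}$. Then
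$$
g''=\big(\chi\sqrt{B+g''}\big)^2-\big(\chi\sqrt B\big)^2 .
$$
The difference of the two corresponding functionals has $a=g'$ and $b=\xi g'-g$. Therefore
$$
\int g'(\xi)h_\xi\,dx-\tfrac12M_g(t),\qquad M_g(t):=\int g(\xi)v^2dx,
$$
converges as $t\to\infty$ in $\cT$.

By \eqref{static}, the first term is $O(D_K^{1/2}+t^{-2})$. By \eqref{mass-weighted}, $|M_g'(t)|\leq C/t$. For any $\delta>0$, the interval $[t,(1+\delta)t]$ contains a time in $\cT$ at which $D_K=o(1)$ as $t\to\infty$. It follows that $M_g(t)$ converges. Together with \eqref{right-empty}, this gives \eqref{nu} for some finite measure $\nu$ on $(c_0,A-1]$.

To identify $\nu$, take $s_n\to\infty$ with $D_K(s_n)\to0$, and a compact interval $K'$ in the interior of $K$. If $x_n/s_n\to c\in K'$, every local limit of $v(x_n+\cdot,s_n)$ satisfies the assumptions of Lemma~\ref{lemma-profile} with this $c$. Lemma~\ref{lemma-extraction}, with $I_n=s_nK'$, shows that $\nu$ has the form \eqref{nu} in the interior of $K'$. Each term has mass at least $m(c_0)$, so the total number of terms is finite.
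\end{proof}

\subsection{Waves with the same speed}

Let $c_*$ be an atom of $\nu$. Choose $d\in(0,1)$ such that $K:=[c_*-d,c_*+d]$ lies in $(c_0,A)$ and contains no other atom. From now on, $\chi$ is a fixed function with support in $[-1,1]$, positive on $[-\frac12,\frac12]$, and with $\int\chi^2=1$. Put
$$
\psi(y):=\int_{-\infty}^y\chi^2,\qquad H_R(z,t):=\int\psi\Big(\frac{x-z}R\Big)h_{c_*}(x,t)\,dx .
$$
The functional \eqref{F} satisfies
\begin{equation}\label{F-H}
\cF(t)=H_{R(t)}(z(t),t)+\frac12\int(b-c_*a)v^2dx,\qquad|b-c_*a|\leq|\sigma-c_*|+|\kappa| .
\end{equation}

The next lemma says that the amount of $h_{c_*}$ lying to the right of a point is nearly the same throughout the group of waves with speed $c_*$. We prove it by comparison along two cones, one opening towards the future and one towards the past. Both cones leave the group on its right side.

\begin{lem}\label{lemma-cones}
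There are constants $H_\infty$ and $C$ such that, for every $R\geq20/d$ and all sequences $t_n\in\cT$ and $z_n\in\R$ with $t_n\to\infty$ and $z_n/t_n\to c_*$,
\begin{equation}\label{H-bound}
\limsup_{n\to\infty}|H_R(z_n,t_n)-H_\infty|\leq C/R .
\end{equation}
\end{lem}

\begin{proof}
First take $z(t)=(c_*+\frac d2)t$ and $R(t)=\frac d4t$. Then $\cF$ converges by \eqref{monotone}, and the integral in \eqref{F-H} converges by \eqref{right-empty} and \eqref{nu}. Hence $H_{R(t)}(z(t),t)$ has a limit as $t\to\infty$ in $\cT$, which we call $H_\infty$.

This limit does not depend on the weight, in the following sense. Let $s_k\in\cT$ satisfy $s_k\to\infty$ and $D_K(s_k)\to0$. Suppose that, for some $\eta>0$,
\begin{equation}\label{gap}
R_k\geq\eta s_k,\qquad[\,\tilde z_k-R_k,\ \tilde z_k+R_k]\subset[(c_*+\eta)s_k,\ (c_*+d)s_k].
\end{equation}
Then $H_{R_k}(\tilde z_k,s_k)\to H_\infty$. Indeed, the two weights differ by a function $\zeta$ with $|\zeta|\leq1$ and $\zeta''=O(s_k^{-2})$. It is supported where $\xi$ lies in a fixed compact subset of $(c_*,c_*+d]$. The mass in that region tends to zero by \eqref{nu}. So $\int\zeta h_{c_*}=\int\zeta h_\xi+o(1)$, which tends to zero by \eqref{static}.

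\emph{The forward cone.} Fix a large $n$. For $t\geq t_n$, take
$$
z(t)=z_n+\Big(c_*+\frac2R\Big)(t-t_n),\qquad R(t)=R+\frac{t-t_n}R .
$$
The region $|y|\leq1$ lies in $\{x\geq c_0t\}$, so Proposition~\ref{prop-monotone} applies. We have $\int_{t_n}^\infty R(t)^{-3}dt=1/(2R)$. Condition \eqref{gap} holds along any sequence of times tending to infinity, and we choose one on which $D_K\to0$. Then \eqref{monotone} and \eqref{F-H} give
$$
H_\infty\leq H_R(z_n,t_n)+C/R .
$$

\emph{The backward cone.} By Proposition~\ref{prop-velocity}, there are $s_n\in\cT\cap[t_n/4,t_n/2]$ with $D_K(s_n)\to0$. For $s_n\leq t\leq t_n$, take
$$
z(t)=z_n+\Big(c_*-\frac2R\Big)(t-t_n),\qquad R(t)=R+\frac{t_n-t}R .
$$
Proposition~\ref{prop-monotone} applies again, and the error integral is at most $1/(2R)$. At time $s_n$, the region $|y|\leq1$ satisfies
$$
\frac1R-o(1)\leq\xi-c_*\leq\frac9R+o(1),
$$
so \eqref{gap} holds. Therefore $H_R(z_n,t_n)\leq H_\infty+C/R+o(1)$.
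\end{proof}

We now exclude collisions and internal oscillations at large times.

\begin{prop}\label{prop-local}
Let $t_n\to\infty$ and $z_n/t_n\to c_*$. Then every locally uniform subsequential limit of $v(z_n+\cdot,t_n)$ is zero or a translate of $G_{c_*}$.
\end{prop}

\begin{proof}
Put
$$
P^n(x,t):=P_{c_*}(z_n+c_*t+x,\,t_n+t),\qquad H^n_R(t):=H_R(z_n+c_*t,\,t_n+t).
$$
Let $S\geq1$ and $R\geq20/d$. Take $\tau_-\in[-2S,-S]$ and $\tau_+\in[S,2S]$, possibly depending on $n$, with $t_n+\tau_\pm\in\cT$. Proposition~\ref{prop-monotone} with $\sigma=c_*$ and $\kappa=0$ gives
\begin{equation}\label{local-dissipation}
\int_{-S}^S\int_{|x|<R/2}(P^n)^2\,dx\,dt\leq CR\,\big|H_R^n(\tau_-)-H_R^n(\tau_+)\big|+\frac{CS}{R^2}.
\end{equation}
By \eqref{H-bound}, the upper limit of the right side is at most $C+CS/R^2$. Along a subsequence, the measures $(P^n)^2dx\,dt$ thus converge vaguely to a measure $\mu$. Letting $R\to\infty$ and then $S\to\infty$, we find $\mu(\R^2)\leq C$.

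We claim that $\mu=0$. Let $R'\geq R$ and $\mu_S:=\mu(\{|t|\geq S\})$. We can choose $\tau_\pm$ so that
$$
\|P^n(\tau_\pm)\|^2_{L^2(-R',R')}\leq\mu_S/S+o(1).
$$
Apply \eqref{static} with $\zeta=\psi(\cdot/R)-\psi(\cdot/R')$, and apply \eqref{H-bound} at the scale $R'$. This gives
$$
\limsup_{n\to\infty}\big|H^n_R(\tau_\pm)-H_\infty\big|\leq C\Big(\sqrt{\frac{\mu_S}{S}}+\frac1{R^2}+\frac1{R'}\Big).
$$
Insert this in \eqref{local-dissipation}, let $R'\to\infty$, and set $R=B\sqrt S$. We obtain
$$
\mu\left(\left\{|t|<S,\ |x|<\tfrac12B\sqrt S\right\}\right)\leq C\Big(B\sqrt{\mu_S}+\frac1{B\sqrt S}+\frac1{B^2}\Big).
$$
Since $\mu$ is finite, $\mu_S\to0$ as $S\to\infty$. Hence $\mu(\R^2)\leq C/B^2$ for every $B$, which proves the claim.

Consequently there are $\tau_n\to0$ such that $P^n(\tau_n)\to0$ in $L^2_{\rm loc}(\R)$. By Lemma~\ref{lemma-profile}, each local limit of $v(z_n+c_*\tau_n+\cdot,t_n+\tau_n)$ is zero or a translate of $G_{c_*}$.

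Finally, $v^2$ is uniformly continuous on $\R\times[0,\infty)$. Indeed, it is uniformly H\"older continuous in $x$, and its averages against a fixed mollifier are uniformly Lipschitz in $t$ by \eqref{mass-weighted}. So each local limit $U$ of $v(z_n+\cdot,t_n)$ is zero or has $|U|$ equal to a translate of $G_{c_*}$. In the second case $U$ has constant sign, and this sign is positive because $U\geq-\theta$.
\end{proof}

\subsection{Proofs of Theorems~\ref{theorem-resolution} and \ref{theorem-criterion}}

\emph{Theorem~\ref{theorem-criterion}(a).} Let $c_*$ and $K$ be as above, and write $\nu(\{c_*\})=N_*m(c_*)$. Let $t_n\to\infty$ be arbitrary. Suppose that $z_n\in t_nK$ and that $v(z_n+\cdot,t_n)$ has a nonzero local limit. Then a fixed amount of mass lies near $z_n$, so $z_n/t_n\to c_*$ by \eqref{nu}.

Proposition~\ref{prop-local} therefore allows us to apply Lemma~\ref{lemma-extraction} with $I_n=t_nK$. Along a subsequence, $v(t_n)$ is approximated in $L^2(I_n)$ by a sum of diverging translates of $G_{c_*}$. By \eqref{nu}, there are exactly $N_*$ of them. Since the sequence $t_n$ was arbitrary, the infimum over $x_1>\dots>x_{N_*}$ of
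$$
\Big\|v(t)-\sum_jG_{c_*}(\cdot-x_j)\Big\|_{L^2(tK)}+\sum_j\Big|\frac{x_j}t-c_*\Big|+\sum_{j<N_*}\frac1{x_j-x_{j+1}}
$$
tends to zero as $t\to\infty$. We choose the positions $x_j(t)$ as near-minimizers.

We do this for each atom, with disjoint intervals $K$. In the remaining part of the region $x>ct$, the mass tends to zero by \eqref{right-empty} and \eqref{nu}. This proves \eqref{positions} and \eqref{resolution-cone}.

\medskip
\emph{Theorems~\ref{theorem-resolution} and \ref{theorem-criterion}(b).} If \eqref{resolution} holds, then $\|v_-(t)\|_{L^\infty}\to0$, since the Gaussians are positive. Conversely, assume that $\|v_-(t)\|_{L^\infty}\to0$, which is automatic for \eqref{constrained}. Then part (a) applies for every large $A$, with $c_0=-A$. The speeds are determined by \eqref{nu}, so they form one sequence $c_1\geq c_2\geq\dots$ with $\sum_jm(c_j)\leq\|v(0)\|^2_{L^2}$. We choose the positions once for each atom.

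By changing each $x_j(t)$ on a bounded time interval, we may arrange that $x_j-x_{j+1}\geq1$ for all $j$ and $t$. Schur's test then gives
\begin{equation}\label{tail}
\Big\|\sum_{c_j<c}G_{c_j}(\cdot-x_j(t))\Big\|_{H^1}^2\leq C\sum_{c_j<c}m(c_j).
\end{equation}

It remains to show that no mass escapes to the left. Let $c<0$. Take a smooth $\zeta\geq0$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. Integrate \eqref{mass-weighted} over $[0,t]$ with the time-independent weight $b=\zeta(x/(|c|t))$. Since $v$ is bounded in $X$, we get
\begin{equation}\label{left-tight}
\limsup_{t\to\infty}\int_{x<ct}v^2\,dx\leq C/|c| .
\end{equation}
Combine \eqref{resolution-cone}, \eqref{tail} and \eqref{left-tight}, and let $c\to-\infty$ through values different from the $c_j$. This proves \eqref{resolution} in $L^2(\R)$. The difference is bounded in $H^1(\R)$, so it also tends to zero in $L^\infty(\R)$. The identity for the mass follows from its conservation. \qed

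\subsection{Discussion}

Some restriction on sign changes is needed for the monotonicity formula. Take $v=e^{c+\ell}\cos(kx)$ with $k^2=\frac23\ell$. The mean of $\Lambda$ divided by the mean of $v^2$ is then $-\frac16\ell^2+O(\ell)$, which is negative for large $\ell$. So $\Lambda$ is not a sum of squares modulo derivatives on all real functions. We do not know whether \eqref{logKdV} has sign-changing localized solutions, such as breathers, that never break up. By Theorem~\ref{theorem-criterion}, such a solution must exceed a definite amplitude with both signs at arbitrarily large times.

After Section~2, the proofs use only the two balance laws in Definition~\ref{def-suitable} and the bound in $X$. They therefore apply to the limits of any approximation scheme that preserves these properties. A natural next step is to derive them from the Hertzian chain itself as $\alpha\to1$.

\end{document}
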